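# The Harmonic Algorithm for $k$ Servers Is Polynomially Competitive

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The Harmonic algorithm answers a request in a metric space by moving one of $k$ servers, chosen with probability inversely proportional to its distance from the request. Raghavan and Snir conjectured that its competitive ratio is $k(k+1)/2$, but the known upper bounds are exponential in $k$. We prove a polynomial bound, valid in every metric space and against an adaptive on-line adversary. In particular, the $k$-server problem has a memoryless algorithm with polynomial competitive ratio. The proof uses a potential function resembling a hitting time formula, which we obtain from time reversal and a mean occupation time formula.

*AMS 2020 Mathematics Subject Classification:* Primary 68W27; Secondary 60J27, 68W20.

*Keywords and phrases:* $k$-server problem; Harmonic algorithm; memoryless algorithm; hitting time; mean occupation measure; time change; potential function.

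## 1. Introduction

Let $(E,d)$ be a metric space in which $k$ servers occupy points $s_1,\dots,s_k$. Requests arrive one at a time. Each must be answered by moving a server to the requested point, at a cost equal to the distance travelled [14]. When an unoccupied point $r$ is requested, the *Harmonic algorithm* moves server $i$ with probability
$$
\frac{1/d(r,s_i)}{\sum_{j=1}^k 1/d(r,s_j)}.\tag{1.1}
$$
When an occupied point is requested it does nothing. The rule is *memoryless*: it consults only the request and the present positions of the servers.

We compare the algorithm with an *adaptive on-line adversary* [4], who chooses each request knowing the algorithm's earlier moves, and answers it at once with $k$ servers of its own. The algorithm is *$c$-competitive* if its mean cost is at most $c$ times that of any such adversary, plus a constant depending on the initial positions.

Raghavan and Snir [15], who introduced (1.1), showed that $c$ cannot in general be less than $k(k+1)/2$, and conjectured that this value is correct. The conjecture is known for $k=2$ [8]. It is also known for the "lazy" adversary, who moves only when its servers coincide with those of the algorithm [2]. For general adversaries, a finite ratio was found for $k=3$ in [5] and for all $k$ by Grove [11]. The best bound I know of is the $O(2^k\log k)$ of Bartal and Grove [3].

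To my knowledge, no memoryless algorithm has been shown to have a subexponential ratio in general metric spaces. The memoryless algorithm of Coppersmith, Doyle, Raghavan and Snir [9] has ratio $k$, but requires a resistive metric. The work function algorithm has a ratio linear in $k$ [13], but depends on the past requests. See [6] and [12] for surveys.

In this paper we show that the Harmonic algorithm is $O(k^{54})$-competitive in every metric space; this is Theorem (3.1). Thus its ratio grows polynomially. I have not tried to optimize the exponent, and the sharp constant $k(k+1)/2$ is not obtained here.

In Fitzsimmons's treatment [10] of Kemeny's constant, a mean hitting time is computed by combining time reversal with a mean occupation formula at the hitting time of a random target. In section 2 we apply this method in each ball of a finite ultrametric space. It exhibits the mean cost of the algorithm as a mixture of truncated distances. In section 3 we define a potential function of similar form in an arbitrary metric space, and reduce the theorem to a drift inequality. This is proved in sections 4 and 5. Three examples make up section 6.

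**Notation.** We write $a\wedge b$ and $a\vee b$ for the minimum and maximum, and $a^+:=a\vee0$. A *configuration* is a $k$-tuple of points of $E$, repetitions allowed. The algorithm's configuration is $S=(s_1,\dots,s_k)$ and the adversary's is $A=(a_1,\dots,a_k)$. Their matching distance is $M(S,A):=\min_\gamma\sum_j d(a_{\gamma(j)},s_j)$, where $\gamma$ runs over the permutations of $\{1,\dots,k\}$.

## 2. One Hole

In this section $E$ has $k+1$ points and the servers occupy all but one of them, the *hole*. The adversary occupies $E\setminus\{s\}$ and requests the hole repeatedly, at no cost to itself, until the hole reaches $s$.

After a time change, the hole becomes the continuous-time chain $X$ that jumps from $x$ to $y$ at rate $1/d(x,y)$. Each of the $k$ possible jumps produces cost at mean rate $1$. So the algorithm's mean cost is $k\,\mathbf E^x[T_s]$, where $T_s$ is the entry time of $s$. The rates are symmetric, so $X$ is its own time reversal and its stationary distribution $\pi$ is uniform. Define
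$$
\lambda(t):=\sum_{y\in E}\frac1{t\vee d(s,y)},\qquad t>0.\tag{2.1}
$$
The function $t\lambda(t)$ increases from $1$ to $k+1$. For $1<\nu<k+1$ let $t_\nu$ be the solution of $t_\nu=\nu/\lambda(t_\nu)$.

**(2.2) Proposition.** *If $d$ is an ultrametric, then*
$$
\begin{aligned}
\mathbf E^x[T_s]&=(k+1)\int_0^{d(x,s)}\frac{dt}{(t\lambda(t))^2}\\
&=\frac{d(x,s)}{k+1}+2(k+1)\int_1^{k+1}\big(d(x,s)\wedge t_\nu\big)\,\frac{d\nu}{\nu^3}.
\end{aligned}\tag{2.3}
$$

The proof rests on the following case of [10; Lem. (3.12)], whose discrete-time form is [1; Prop. 2.4].

**(2.4) Lemma.** *Let $\mu$ be a distribution on $E$, and let $U$ be a stopping time of finite mean such that $X_U$ has law $\mu$ under $\mathbf P^\mu$. Then*
$$
\mathbf E^\mu\int_0^U 1_C(X_t)\,dt=\pi(C)\,\mathbf E^\mu[U],\qquad\forall C\subset E.
$$

*Proof of Proposition (2.2).* In an ultrametric space, $d(x,y)=d(s,x)\vee d(s,y)$ whenever $d(s,x)\ne d(s,y)$. Hence $d(s,X_t)$ is a Markov chain, and $H(x):=\mathbf E^x[T_s]$ depends only on $d(s,x)$.

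Let $t'<t''$ be consecutive values of $d(s,\cdot)$. Let $C$ be the closed ball of radius $t'$ about $s$, and $n$ its cardinality. Let $\mu$ be the uniform distribution on $C$, and put $q:=\sum_{y\notin C}1/d(s,y)$.

Every point of $C$ jumps to $y\notin C$ at rate $1/d(s,y)$, so $X$ leaves $C$ at rate $q$. Reversing these jumps, we see that $X$ enters $C$ at a random target with law $\mu$. Lemma (2.4) therefore applies to the first return $U$ to $C$ after leaving it, and gives $q\,\mathbf E^\mu[U]=(k+1)/n$. The mean time to reach $C$ from $y\notin C$ is $H(y)-\mu(H)$, so this says that
$$
1+\sum_{y\notin C}\frac{H(y)-\mu(H)}{d(s,y)}=\frac{k+1}n.\tag{2.5}
$$

Suppose that $x\neq s$ and that $t=d(s,x)$ is $t'$ or $t''$. The first-step equation at $x$ can be written
$$
\sum_{y\in E}\frac{H(y)-H(x)}{t\vee d(s,y)}=-1 .
$$
Because $t\lambda(t)=n+qt$ on $[t',t'']$, this and (2.5) give
$$
H(x)-\mu(H)=\frac{(k+1)\,t}{n(n+qt)}.
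$$
The same formula holds trivially when $t=t'=0$. The derivative of its right side is $(k+1)(t\lambda(t))^{-2}$. Adding the increments over consecutive intervals proves the first equality in (2.3). For the second, put $N=t\lambda(t)$ in the identity $N^{-2}=(k+1)^{-2}+\int_N^{k+1}2\nu^{-3}\,d\nu$ and use Fubini's theorem. ∎

**(2.6) Remark.** The potential of section 3 shares two features with (2.3). The distance is truncated at levels of the form $\nu/\lambda$, and the weights of the levels decay only polynomially in $\nu$.

## 3. General Metric Space

From now on $(E,d)$ and the adversary are arbitrary. Let $C_N$ and $C_N^*$ be the costs of the first $N$ requests to the Harmonic algorithm and to the adversary, starting from configurations $S_0$ and $A_0$.

**(3.1) Theorem.** *For all $k\ge1$ and $N\ge1$,*
$$
\mathbf E[C_N]\le 4\cdot10^{10}\,k^{54}\,\big(\mathbf E[C_N^*]+M(S_0,A_0)\big).
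$$

We begin by constructing the potential. Fix the constants
$$
\varepsilon:=1/50,\qquad Q:=2500,\qquad B:=10^9.
$$
Let $n_0:=1$ and $n_{l+1}:=\lfloor 3n_l/2\rfloor+1$, so that
$$
n_{l+1}-1\le\tfrac32\,n_l<n_{l+1}\le2n_l.\tag{3.2}
$$
Let $L$ be the first index with $n_L>k$. The *levels* are $l=0,1,\dots,L$, and level $l$ has weight $w_l:=B^{L-l}$. Since $(3/2)^{L-1}\le k$ and $B\le(3/2)^{52}$,
$$
W:=\sum_{l=0}^Lw_l\le2B^L\le2\cdot10^9\,k^{52}.\tag{3.3}
$$

For $l<L$ and $x\in E$, let $R_l(x)$ be the $n_l$-th smallest of the numbers $d(x,a_1),\dots,d(x,a_k)$. In analogy with (2.1) and $t_\nu$, define
$$
\lambda_l(x):=\frac{n_l}{R_l(x)}+\sum_{i=1}^k\frac1{R_l(x)\vee d(x,s_i)},
\qquad
\tau_l(x):=\frac{\varepsilon\, n_l}{\lambda_l(x)},\tag{3.4}
$$
with $\tau_l(x):=0$ if $R_l(x)=0$. At the top level put $R_L=\tau_L\equiv\infty$. Notice that the radius $R_l$ is determined by the adversary's servers, while the sum in (3.4) runs over those of the algorithm.

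The potential is
$$
\Phi(S,A):=\min_\gamma\ \sum_{l=0}^Lw_l\sum_{j=1}^k\big(d(a_{\gamma(j)},s_j)\wedge\tau_l(s_j)\big).\tag{3.5}
$$
Clearly $0\le\Phi\le W\cdot M$. The use of a weighted minimum matching, with an exchange of partners after each move, goes back to [11] and [3], where the weights are exponential in $k$.

**(3.6) Lemma.** *Let $l<L$.*

*(a) $R_l$ is $1$-Lipschitz, $\tau_l$ is $\varepsilon$-Lipschitz, and $\tau_l\le\varepsilon R_l$. If $R_l(x)>0$, then*
$$
|\tau_l(y)-\tau_l(x)|\le\frac{\tau_l(x)}{R_l(x)}\,d(x,y),\qquad\forall y\in E.\tag{3.7}
$$

*(b) If one of the adversary's servers moves a distance $\delta$, then $\Phi$ increases by at most $kW\delta$.*

*Proof.* (a) An order statistic of $1$-Lipschitz functions is $1$-Lipschitz. Also $\lambda_l\ge n_l/R_l$, which gives $\tau_l\le\varepsilon R_l$.

Now $\tau_l(x)$ is an increasing function, homogeneous of degree one, of the lengths $R_l(x)$ and $R_l(x)\vee d(x,s_i)$, $1\le i\le k$. Each of these is at least $R_l(x)$, and changes by at most $\delta:=d(x,y)$ when $y$ replaces $x$. So each is multiplied by a factor between $1-\delta/R_l(x)$ and $1+\delta/R_l(x)$. This proves (3.7), and with it the $\varepsilon$-Lipschitz bound when $R_l(x)>0$. If $R_l(x)=0$, then $\tau_l(y)\le\varepsilon R_l(y)\le\varepsilon\delta$.

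(b) The move changes $R_l(x)$ by at most $\delta$. By the same argument it changes $\tau_l(x)$ by at most $\varepsilon\delta$. Thus each truncated distance in (3.5) changes by at most $\delta$. ∎

We use the time change of section 2. While a request $r$ is pending, server $i$ jumps to $r$ at rate $1/d(r,s_i)$. Write $S^i$ for the configuration obtained from $S$ by that jump, and put
$$
\mathcal L_r\Phi(S,A):=\sum_{i=1}^k\frac{\Phi(S^i,A)-\Phi(S,A)}{d(r,s_i)}.
$$
The proof of the next result occupies sections 4 and 5.

**(3.8) Proposition.** *If $r$ is occupied by $A$ but not by $S$, then $\mathcal L_r\Phi(S,A)\le-1/20$.*

*Proof of Theorem (3.1).* Consider one request $r$. The adversary moves first, and by Lemma (3.6)(b) this raises $20k\,\Phi$ by at most $20k^2W$ times its cost. Now $A$ occupies $r$.

If $S$ also occupies $r$, nothing more happens. Otherwise let $\Lambda:=\sum_i1/d(r,s_i)$. By (1.1), the conditional mean cost of the algorithm's move is $k/\Lambda$. By Proposition (3.8), the conditional mean change in $20k\,\Phi$ is $20k\,\mathcal L_r\Phi/\Lambda\le-k/\Lambda$. Induction on $N$ gives
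$$
\mathbf E\big[C_N+20k\,\Phi(S_N,A_N)\big]\le20k^2W\,\mathbf E[C_N^*]+20k\,\Phi(S_0,A_0).
$$
The theorem follows from (3.3) and $0\le\Phi\le W\cdot M$. ∎

## 4. The Drift at a Single Level

In this section and the next, $S$, $A$ and $r$ are as in Proposition (3.8). Relabel the servers so that the identity permutation attains the minimum in (3.5) and $a_1=r$. Put
$$
s:=s_1,\qquad \rho_i:=d(r,s_i)>0,\qquad e_i:=d(a_i,s_i),\qquad d_i:=d(s,s_i),\qquad e:=e_1=\rho_1.
$$

Fix a level $l$ and suppress it from the notation, writing $n=n_l$, $\tau=\tau_l$, and so on. Define
$$
f_i:=e_i\wedge\tau(s_i),\qquad g_i:=d(a_i,s)\wedge\tau(s),\qquad u=u_l:=e\wedge\tau(s),
$$
so that $u=f_1=g_1$. Define also
$$
\sigma_i:=\begin{cases}1,&\rho_i\le R(s_i),\\ \tau(s_i)/(\varepsilon\rho_i),&\rho_i>R(s_i),\end{cases}
$$
which lies in $[0,1]$, and
$$
D_l:=\sum_{i=1}^k\frac{g_i-u-\sigma_if_i}{\rho_i}.\tag{4.1}
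$$

**(4.2) Proposition.** $\ \mathcal L_r\Phi(S,A)\le\sum_{l=0}^Lw_lD_l$.

The difficulty is that moving one server changes the truncations at all the others. The next lemma shows that the truncation at $s_j$ grows at a relative rate no greater than $1/\rho_j$, which is the rate at which server $j$ is itself called away.

Let $\tau^i$ denote $\tau$ computed for $(S^i,A)$, and put $\eta_{ij}:=(\tau^i(s_j)/\tau(s_j)-1)^+$. If $R(s_j)$ is $0$ or $\infty$, then $\tau^i(s_j)=\tau(s_j)$ and we set $\eta_{ij}:=0$.

**(4.3) Lemma.** *If $\rho_j\le R(s_j)$, then $\eta_{ij}=0$ for all $i\ne j$. In all cases,*
$$
\sum_{i\ne j}\frac{\eta_{ij}}{\rho_i}\le\frac{1-\sigma_j}{\rho_j}.\tag{4.4}
$$

*Proof.* We may assume that $R:=R(s_j)$ is positive and finite. Write $\lambda:=\lambda(s_j)$ and $m_i:=R\vee d(s_j,s_i)$. The jump of server $i$ replaces the term $1/m_i$ of $\lambda$ by $1/(R\vee\rho_j)$. If $\rho_j\le R$ this cannot decrease $\lambda$, so $\eta_{ij}=0$.

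Suppose that $\rho_j>R$. By the triangle inequality, $\rho_j-m_i\le\rho_i$. So the decrease in $\lambda$ is
$$
\frac1{m_i}-\frac1{\rho_j}\le\frac{\rho_i}{m_i\rho_j}.
$$
The new value of $\lambda$ is at least $\lambda-1/R$. Because $\sum_{i\ne j}1/m_i=\lambda-(n+1)/R$,
$$
\sum_{i\ne j}\frac{\eta_{ij}}{\rho_i}
\le\frac1{\rho_j}\cdot\frac{\lambda-(n+1)/R}{\lambda-1/R}
\le\frac1{\rho_j}\Big(1-\frac n{R\lambda}\Big).
$$
Finally, $n/(R\lambda)=\tau(s_j)/(\varepsilon R)\ge\sigma_j$. ∎

*Proof of Proposition (4.2).* We bound $\Phi(S^i,A)$ by choosing a matching. Server $i$, now at $r$, is matched with $a_1=r$ and contributes nothing. If $i\ne1$, then $s$ is matched with $a_i$. All other pairs are kept.

At level $l$, a kept pair $j$ contributes at most $f_j(1+\eta_{ij})$. For $i\neq1$, the new pair $(a_i,s)$ contributes at most $g_i(1+\eta_{i1})$. Moreover $g_i\eta_{i1}\le f_1\eta_{i1}$. Indeed, if $\tau(s)\le e$ then $g_i\le\tau(s)=f_1$, while if $\tau(s)>e$ then $\rho_1\le R(s)$ and $\eta_{i1}=0$.

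So the level-$l$ sum in (3.5) increases by at most
$$
g_i-u-f_i+\sum_{j\ne i}f_j\eta_{ij}.
$$
This is also correct for $i=1$, because $g_1=u$. Divide by $\rho_i$ and sum over $i$. By (4.4) the result is at most $D_l$. ∎

Call the level *saturated* if $\tau(s)\le e$, and *unsaturated* otherwise. At a given level, call the index $i$

- *near* if $d_i\le R(s)/4$, and *far* otherwise;
- *short* if $e_i<\tau(s_i)$, and *long* otherwise.

Let $I$ be the set of near short indices and $J$ the set of near long indices. The top level is unsaturated, and there every index is in $I$.

**(4.5) Lemma.** *(a) At a saturated level $g_i\le u$ for all $i$, so every term of (4.1) is non-positive.*

*(b) If $u>0$, then $\operatorname{card}(I)\le n-1$.*

*(c) At an unsaturated level,*
$$
D_l\le\frac n{10}+\sum_{i\in I}\frac{d(a_i,s)-e-e_i}{\rho_i}-(1-\varepsilon)\sum_{i\in J}\frac e{\rho_i}.\tag{4.6}
$$
*Each term of the first sum is at most $1$. In particular, $D_l\le1.1\,n$.*

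*Proof.* Write $R:=R(s)$ and $\tau:=\tau(s)$. Part (a) holds because $u=\tau$.

(b) At the top level, $k\le n-1$. At other levels $u>0$ implies $R>0$, and for $i\in I$,
$$
d(s,a_i)\le d_i+e_i\le R/4+\varepsilon R(s_i)\le R/4+\tfrac54\varepsilon R<R.
$$
By the definition of $R$, there are at most $n-1$ such indices.

(c) Here $u=e$. We have $d(a_i,s)\le e_i+\rho_i+e$, which gives the bound on the terms of the first sum. At the top level (4.6) is immediate. So let $l<L$; then $e<\tau\le\varepsilon R$.

If $i$ is far, then $\rho_i\ge d_i-e\ge(1-4\varepsilon)d_i\ge(R\vee d_i)/5$. Since $g_i\le\tau$, the $i$-th term of (4.1) is at most $5\tau/(R\vee d_i)$.

If $i$ is near, then $\rho_i\le e+d_i\le3R/4\le R(s_i)$, so $\sigma_i=1$. For $i\in I$ we have $f_i=e_i$, and the $i$-th term is at most the one displayed in (4.6). For $i\in J$, (3.7) and $d_i\le\rho_i+e$ give
$$
f_i=\tau(s_i)\ge\tau-(\tau/R)\rho_i-\varepsilon e.
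$$
So the $i$-th term is at most $\tau/R-(1-\varepsilon)e/\rho_i$, and here $R=R\vee d_i$.

The terms involving $\tau$ add up to at most $5\tau\lambda(s)=5\varepsilon n=n/10$. ∎

**(4.7) Remark.** The bound $D_l\le1.1\,n_l$ holds however many of the algorithm's servers crowd around the request. This is the purpose of the sum over $S$ in (3.4). Lemma (4.3) is what allows us to include that sum.

## 5. The Critical Level

It remains to find one level whose drift outweighs the positive terms permitted by Lemma (4.5)(c). From here on, $l$ is a level that maximizes $Q^{-l}u_l$. We write
$$
u:=u_l,\qquad n:=n_l,\qquad R:=R_l(s),\qquad \tau:=\tau_l(s).
$$
Because $u_L=e>0$, we have $0<u\le e$, and
$$
u_m\le Q^{m-l}u,\qquad m=0,1,\dots,L.\tag{5.1}
$$
In particular, each level $m<l$ is saturated, with $\tau_m(s)\le u/Q$.

Put $n':=n_{l-1}$ if $l\ge1$, and $n':=1$ if $l=0$. By (3.2), $n\le2n'$ and $n-1\le\frac32n'$.

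**(5.2) Proposition.** $\ D_l\le-\dfrac{n'}{10}\Big(\dfrac ue\Big)^2$.

The optimality of the matching enters through the following lemma.

**(5.3) Lemma.** *If $d(a_i,s)\le u/10$, then $d_i\le1.2\,\tau$, and $i$ is near and short at level $l$.*

*Proof.* There is nothing to prove if $l=L$, so let $l<L$. Note that $i\ne1$ and $d_i\le u/10+e_i$.

Suppose that $i$ is short at some level $m<L$. By Lemma (3.6)(a),
$$
\tau_m(s_i)\le\tau_m(s)+\varepsilon\big(u/10+\tau_m(s_i)\big),
$$
and so
$$
e_i<\tau_m(s_i)\le1.03\,\tau_m(s)+u/400.\tag{5.4}
$$
This holds trivially for $m=L$.

Now assume, for a contradiction, that $i$ is long at level $l$. Then $e_i\ge\tau_l(s_i)\ge u-\varepsilon(u/10+e_i)$, so $e_i>u/2$. For $m<l$ the right side of (5.4) is less than $u/2$. Hence $i$ is long at every level $m\le l$.

Exchange partners, matching $s$ with $a_i$ and $s_i$ with $r$. The level-$m$ sum in (3.5) changes by
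$$
\big[d(a_i,s)\wedge\tau_m(s)-u_m\big]+\big[\rho_i\wedge\tau_m(s_i)-e_i\wedge\tau_m(s_i)\big].
$$
The first bracket is never positive, and it is at most $-0.9\,u$ when $m=l$. The second bracket is non-positive at the levels where $i$ is long.

At a level where $i$ is short we have $m>l$. Since $\rho_i-e_i\le d(r,a_i)\le1.1\,e$, (5.4) and (5.1) bound the second bracket there by
$$
(1.1\,e)\wedge\tau_m(s_i)\le1.1\,u_m+u/400\le2Q^{m-l}u.
$$
The total weighted change is therefore at most
$$
w_l\,u\Big(-0.9+2\sum_{j\ge1}(Q/B)^j\Big)<0.
$$
This contradicts the optimality of the matching.

Thus $i$ is short at level $l$. By (5.4) and $u\le\tau$, we get $d_i\le u/10+e_i\le1.2\,\tau\le R/4$. ∎

*Proof of Proposition (5.2).* Suppose first that $l=0$. Then $\tau\le\varepsilon R\le\varepsilon e$, so the level is saturated and $u=\tau$. Also $\sigma_1\ge u/e$. Keeping only the term $i=1$ of (4.1), we get $D_0\le-(u/e)^2$.

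Now let $l\ge1$. The truncation $\tau_{l-1}(s)$ can be much smaller than $u$ for two reasons: many of the adversary's servers lie close to $s$, or many of the algorithm's do.

*Case 1: $R_{l-1}(s)\le u/10$.* Choose a set $K$ of $n'$ indices with $d(a_i,s)\le u/10$. By Lemma (5.3), $K\subset I$.

If level $l$ is saturated, then $\tau=u$. For $i\in K$ we have $g_i\le u/10$ and $\rho_i\le e+d_i\le2.2\,e$. By Lemma (4.5)(a),
$$
D_l\le-n'\,\frac{0.9\,u}{2.2\,e}\le-\frac{n'}{10}\Big(\frac ue\Big)^2.
$$

If level $l$ is unsaturated, then $u=e$. For $i\in K$ we have $\rho_i\le1.1\,e+e_i$, so
$$
\frac{d(a_i,s)-e-e_i}{\rho_i}\le-\frac{0.9\,e+e_i}{1.1\,e+e_i}\le-\frac9{11}.
$$
The set $I\setminus K$ has at most $n-1-n'\le n'/2$ elements. Hence (4.6) gives
$$
D_l\le n'\Big(\frac15+\frac12-\frac9{11}\Big)\le-\frac{n'}{10}.
$$

*Case 2: $R_{l-1}(s)>u/10$.* Put
$$
p_i:=\frac{u/10}{(u/10)\vee d_i}\le1.
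$$
From (3.4) and $\tau_{l-1}(s)\le u/Q$,
$$
n'+\sum_{i=1}^kp_i\ \ge\ \frac u{10}\,\lambda_{l-1}(s)\ \ge\ \frac{\varepsilon Q\,n'}{10}=5n'.
$$
The indices in $I$ contribute at most $1.5\,n'$ to $\sum_ip_i$, by Lemma (4.5)(b). A far index has $p_i\le u/(10d_i)\le0.4\,\tau/(R\vee d_i)$. So the far indices contribute at most $0.4\,\varepsilon n\le0.1\,n'$. It follows that $\sum_{i\in J}p_i\ge2.4\,n'$. Because $p_i\rho_i\le p_i(e+d_i)\le1.1\,e$,
$$
\sum_{i\in J}\frac e{\rho_i}\ge2n'.\tag{5.5}
$$

If level $l$ is unsaturated, then (4.6) and (5.5) give
$$
D_l\le(0.2+1.5-1.96)\,n'\le-n'/10.
$$

If level $l$ is saturated, let $i\in J$. By (3.7), $f_i=\tau_l(s_i)\ge\frac34\tau=\frac34u$. We claim that $\sigma_i\ge u/e$. This is clear if $\rho_i\le R_l(s_i)$. Otherwise $\rho_i>3R/4\ge3d_i$, and then $\rho_i\le e+d_i$ forces $\rho_i\le\frac32e$. So $\sigma_i\ge u/(2\varepsilon e)\ge u/e$, as claimed. Lemma (4.5)(a) and (5.5) now give
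$$
D_l\le-\sum_{i\in J}\frac{\sigma_if_i}{\rho_i}\le-\frac32\,n'\Big(\frac ue\Big)^2 .\qquad∎
$$

*Proof of Proposition (3.8).* Saturated levels have $D_m\le0$, and these include all $m<l$.

Let $m=l+j$, with $j\ge1$, be unsaturated. Then $e=u_m\le Q^ju$ by (5.1), and $n_m\le2^{j+1}n'$. By Lemma (4.5)(c),
$$
D_m\le1.1\,n_m\le2.2\,(2Q^2)^j\,n'\Big(\frac ue\Big)^2.
$$
Since $2Q^2/B=1/80$, Propositions (4.2) and (5.2) yield
$$
\mathcal L_r\Phi(S,A)\le w_l\,n'\Big(\frac ue\Big)^2\Big(-\frac1{10}+\frac{2.2}{79}\Big)\le-\frac{w_l}{20}\Big(\frac ue\Big)^2.
$$
Finally, (5.1) with $m=L$ shows that $w_l(u/e)^2\ge(B/Q^2)^{L-l}\ge1$. ∎

**(5.6) Remark.** The argument loses the constant factor $B$ each time the number of the adversary's servers around $s$ grows by the factor $3/2$. There are only $O(\log k)$ such steps, whatever the range of distances, and this is why the bound is polynomial. In (2.3) nothing is lost from one level to the next. I do not know whether that can be achieved for a general adversary.

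## 6. Examples

**(6.1) Example.** Proposition (2.2) recovers the lower bound of [15]. Let $E$ have $k+1$ points, with $d(x,s)=\delta<1$ and all other distances equal to $1$. The adversary moves a server from $s$ to $x$ and requests the hole until it reaches $s$. It then repeats this with $x$ and $s$ interchanged.

Each round costs the adversary $\delta$. For $t\le\delta$ we have $t\lambda(t)=1+t/\delta+(k-1)t$, so a round costs the algorithm, in the mean,
$$
k\,\mathbf E^x[T_s]=\frac{k(k+1)\,\delta}{2+(k-1)\delta}.
$$
The ratio of the two costs tends to $k(k+1)/2$ as $\delta\downarrow0$. So the exponent in Theorem (3.1) cannot be lowered below $2$.

**(6.2) Example.** Let $E=\{z_0,\dots,z_k\}$, with $d(z_i,z_j)=b^{\,i\vee j}$ for $i\ne j$, and take $s=z_0$. Put the hole at $z_1$. As $b\to\infty$, the drift of the matching distance $M$ tends to $k-2$. So the top level of (3.5) is not by itself a potential.

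There are $k$ widely separated scales here, and losing a constant factor at each would give an exponential bound. On the other hand, (2.3) gives
$$
\lim_{b\to\infty}\frac{\mathbf E^{z_j}[T_s]}{d(z_j,s)}=\frac{k+1}{j(j+1)}.
$$
The scales from $j$ to $3j/2$ thus carry comparable weights, and (3.5) treats them as a single level.

**(6.3) Example.** The factor $1/\rho_j$ in (4.4) cannot be improved. Let $E=\mathbf R$ and $k\ge2$. Put $s_1=0$ and $a_1=r>1$, and put all the other servers of both players at $1$.

At level $0$ we have $R(s_1)=1$ and $\lambda(s_1)=k+1$. A jump from $1$ to $r$ reduces $\lambda(s_1)$ to $k+1/r$. Therefore
$$
\sum_{i\ne1}\frac{\eta_{i1}}{\rho_i}=\frac{k-1}{kr+1},
$$
which tends to $1/\rho_1$ as $k\to\infty$. This explains the form of (3.4): the algorithm's servers enter only through the first power of $1/\lambda$, and the steep weights $w_l$ are attached to counts of the adversary's servers.
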